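\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}

\title[The converse of the Gauss--Bonnet--Chern theorem]{Convex integration and the converse of the Gauss--Bonnet--Chern theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of prescribing the Gauss--Bonnet--Chern curvature $K_g$, i.e. the Pfaffian of the curvature tensor, on a closed connected manifold $M$ of dimension $2k\ge4$. We prove that the Gauss--Bonnet--Chern formula is the only restriction: if $g_0$ is a metric and $f$ is a smooth function with $\int f\,dv_{g_0}=(2\pi)^k\chi(M)$, then $g_0$ is a uniform limit of smooth metrics $g$ with $K_g=f$ and $dv_g=dv_{g_0}$. Hence every representative of the Euler class is the Euler form of a metric, and the Kazdan--Warner description of the curvature functions of closed surfaces holds in all even dimensions. In particular, every closed connected even-dimensional manifold has a metric with constant $K_g$. Following the approach of Jovanovic and Zelenko to corank two distributions, we restrict the curvature to hyperplanes and compute convex hulls of connected components by means of degenerate directions. The role of their resultant is played by Chern's boundary polynomial.
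\end{abstract}
\maketitle

\section{Introduction}

The \emph{Gauss--Bonnet--Chern curvature} $K_g$ of a Riemannian metric $g$ on a manifold $M$ of dimension $n=2k$ is the Pfaffian of its curvature form divided by the volume element. For $n=2$ it is the Gaussian curvature, and for $n=4$ it equals $\frac18(|\mathrm{Rm}|^2-4|\mathrm{Ric}|^2+\mathrm{Scal}^2)$. The density $K_g\,dv_g$ is the \emph{Euler form} of $g$. If $M$ is closed, then \cite{Chern}
\begin{equation}\label{GBC}
\int_MK_g\,dv_g=(2\pi)^k\chi(M).
\end{equation}
The converse problem asks whether \eqref{GBC} is the only restriction on the Euler form, or on the function $K_g$. It goes back to the work on prescribed curvature of the 1970s; see \cite{Kazdan} for an account of this subject. The earlier results closest to ours are of two kinds.

\begin{enumerate}
\item For surfaces the answer is positive. This is due to Wallach and Warner \cite{WW} for forms, and to Kazdan and Warner \cite{KW1,KW2} for functions. Both proofs use elliptic equations for a conformal factor.
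\item For locally conformally flat metrics $K_g$ is a multiple of the $k$th elementary symmetric function of the Schouten tensor. For $n=4$ the same holds for all metrics, up to a multiple of the squared norm of the Weyl tensor. The resulting fully nonlinear equations in a conformal class have been studied extensively, starting with \cite{Viaclovsky,CGY}. Their ellipticity requires sign conditions on the curvature.
\end{enumerate}
As far as we know, the problem has remained open in every dimension $n\ge4$, even for constant functions. We also mention Lohkamp's $h$-principles \cite{Lohkamp}, which concern upper bounds on the scalar and Ricci curvatures. The scalar curvature, unlike $K_g$, cannot in general be raised by a $C^0$-small change of the metric.

In this paper we solve the problem by convex integration. To describe the differential relation behind the solution, we use the algebra of double forms \cite{Kulkarni}. For a vector space $V$, factorwise exterior multiplication makes $\bigoplus_p\Lambda^pV^*\otimes\Lambda^pV^*$ a commutative algebra. For $\omega\in V^*$ put $\hat\omega=\omega\otimes\omega$, and let $\CC^p=\CC^p(V)$ be the span of the products $\hat\omega_1\cdots\hat\omega_p$. Then $\CC^1$ consists of the symmetric bilinear forms, and $\CC^2$ of the algebraic curvature tensors. For $\omega\neq0$ we have
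\begin{equation}\label{null}
\hat\omega\cdot(\omega\otimes\omega'+\omega'\otimes\omega)=0\quad\text{for all }\omega',\qquad\qquad \hat\omega Z=0\iff Z|_{\ker\omega}=0 .
\end{equation}
A volume element gives an isomorphism $*\colon\CC^{\dim V}\to\mathbb R$, and the product pairs $\CC^p$ perfectly with $\CC^{\dim V-p}$. We normalize the curvature tensor $R$ so that $R=g^2/2$ on the unit sphere. Then $K_g=*R^k/k!$. Throughout the paper
\[
n=2k\ge4,\qquad d=n-1,\qquad j=k-2 .
\]

\begin{definition}
Let $\dim H=d$ and $Q\in\CC^2(H)$. Put $E(S)=*(SQ^{k-1})/(k-1)!$ for $S\in\CC^1(H)$. The tensor $Q$ is called \emph{hyperbolic} if the quadratic form $\omega\mapsto E(\hat\omega)$ is indefinite, i.e. takes both signs.
\end{definition}

For $n=4$ this says that the sectional curvature of $Q$ takes both signs. Let $H$ be a field of tangent hyperplanes.
\medskip

\textbf{Relation $\mathfrak H$:} \emph{the $2$-jet of a metric belongs to $\mathfrak H$ if the restriction of its curvature tensor to $H$ is hyperbolic.}
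\medskip

We will see that $\mathfrak H$ is ample, and that the equation $K_g=f$ is flexible near solutions of $\mathfrak H$. This leads to the main theorem.

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $2k\ge4$, let $g_0$ be a smooth metric on $M$, and let $f\in C^\infty(M)$ satisfy $\int_Mf\,dv_{g_0}=(2\pi)^k\chi(M)$. Then every $C^0$-neighborhood of $g_0$ contains a smooth metric $g$ with
\[
K_g=f,\qquad dv_g=dv_{g_0}.
\]
\end{theorem}

The manifold need not be orientable. The approximation statement fails for surfaces, where a smooth uniform limit of flat metrics is flat. Accordingly, for $k=1$ there are no hyperbolic tensors.

The starting point of the proof is the method of Jovanovic and Zelenko \cite{JZ}. They restrict the Levi pencil of a distribution to a hyperplane and arrive at the complement of a resultant hypersurface. Each component of this complement has full convex hull, because its closure contains a spanning set of degenerate directions together with their opposites. (They trace this last argument to \cite{Gromov,EM}.) We restrict the curvature tensor to a hyperplane and arrive at a level hypersurface of Chern's boundary polynomial. The degenerate directions are now the rank one forms $\pm\hat\omega$ with $E(\hat\omega)=0$. They show that every hyperbolic component has full convex hull, even after it is embedded by all minors (Theorem \ref{hull}). The other components may be convex, and the purpose of $\mathfrak H$ is to avoid them; compare \cite{MAdP}.

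The remaining ingredients also have precedents. Convex integration on a level set of a minor appears, for Lipschitz maps, in \cite{MS}. Expansions of rapidly oscillating metrics go back to \cite{CB}. Our passage from approximate to exact solutions combines the smoothing of \cite{Nash} with repeated corrections at one frequency, in the spirit of \cite{Kallen}.

Convex integration needs a formal solution. The next proposition, proved in Appendix \ref{appA}, says that there is no topological obstruction to finding one. From now on $\mu=dv_{g_0}$.

\begin{proposition}\label{formal}
Let $t$ be a Morse function on $M$ with critical set $\Sigma$, and let $H=\ker dt$. There are a metric $g$ with $dv_g=\mu$, arbitrarily $C^0$-close to $g_0$, and a field $Q$ of hyperbolic tensors on $H$ over $M\setminus\Sigma$, such that near $\Sigma$ the following holds.
\begin{enumerate}
\item $K_g=f$ and $Q=R|_H$.
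\item The restriction of $R$ to every hyperplane is hyperbolic, and the restriction of $R^j$ to every subspace of codimension two is nonzero.
\end{enumerate}
\end{proposition}

Theorem \ref{main} gives the following complete answers.

\begin{corollary}\label{cor}
Let $M$ be a closed connected manifold of dimension $2k\geq 4$.
\begin{enumerate}
\item A smooth density is the Euler form of a metric if and only if its integral is $(2\pi)^k\chi(M)$.
\item A smooth function $f$ equals $K_g$ for some metric $g$ if and only if: $f$ is positive somewhere, when $\chi(M)>0$; $f$ is negative somewhere, when $\chi(M)<0$; $f$ changes sign or $f\equiv0$, when $\chi(M)=0$.
\item The metrics with constant $K_g$ are $C^0$-dense in the space of all metrics.
\end{enumerate}
\end{corollary}

Indeed, for (1) divide the density by $dv_{g_0}$. The condition in (2) says exactly that $\int f\mu=(2\pi)^k\chi(M)$ for some positive density $\mu$. For (3) take $f$ constant.

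For example, $\mathbb{CP}^2\#\mathbb{CP}^2\#(S^1\times S^3)\#(S^1\times S^3)$ has a metric whose Euler form vanishes identically. It cannot be assembled from local products with a line, since the Pontryagin number of this manifold is not zero.

Section \ref{ample_sec} recalls Gromov's theorem and computes the convex hulls. Theorem \ref{main} is proved in Section \ref{proof_sec}. There we write $K_g$ in terms of the level sets of $t$ (Subsection \ref{prelim}), solve an averaged equation (Subsections \ref{ampleH}--\ref{relaxed_sec}), construct solutions to infinite order (Subsection \ref{formal_sec}), and correct them to exact ones (Subsections \ref{gap_sec} and \ref{exact_sec}). The appendices contain the proof of Proposition \ref{formal} and a codimension estimate.

\section{Ampleness and convex integration}\label{ample_sec}

Let $X$ be a fiber bundle. A \emph{principal subspace} associated with a covector $\xi\ne0$ is an affine subspace of a fiber of $X^{(r)}\to X^{(r-1)}$ whose directions are the tensors $\xi^{\otimes r}\otimes v$ with $v$ vertical. A relation $\mathcal R\subset X^{(r)}$ is \emph{ample} if, for every principal subspace, each component of its intersection with $\mathcal R$ has the whole subspace as its convex hull.

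\begin{theorem}[Gromov {\cite[\S2.4.3]{Gromov}}; see also \cite{Spring}]\label{gromov}
Let $\mathcal R\subset X^{(r)}$ be open and ample, and let $F$ be a section of $\mathcal R$ which is holonomic near a closed set $Z$. Then $\mathcal R$ has a smooth solution which is arbitrarily $C^0$-close to the section of $X$ underlying $F$, and which coincides with it near $Z$.
\end{theorem}

We also need a version of ampleness for hypersurfaces. Let $\dim H=d$. We identify a linear function $E$ on $\CC^1(H)$ with the quadratic form $E(\hat\omega)$ on $H^*$, and write $E^\perp=\{S\in\CC^1:E(S)=0\}$. A covector is \emph{regular null} if it is isotropic for this form and does not lie in its kernel. Such covectors exist if and only if $E$ is indefinite.

\begin{lemma}\label{span}
Let $E$ be indefinite. Then the forms $\hat\omega$ with $\omega$ regular null span $E^\perp$, and the products of two elements of $E^\perp$ span $\CC^2$.
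\end{lemma}

\begin{proof}
The form $E$ is either irreducible or a product of two independent real linear forms. In both cases a quadratic form vanishing on all regular null covectors is a multiple of $E$. This is the first assertion. If a linear function $Z$ on $\CC^2$ vanishes on $E^\perp\cdot E^\perp$, then $Z(SS')=E(S)E'(S')+E'(S)E(S')$ for some $E'$. Since $\hat\omega\hat\omega=0$, we get $E(\hat\omega)E'(\hat\omega)\equiv0$. So $E'=0$.
\end{proof}

For $u\in\CC^1$ put $\mm(u)=e^u-1\in\CC^+:=\CC^1\oplus\dots\oplus\CC^d$. The components of $\mm(u)$ are the minors of $u$. A \emph{Monge--Amp\`ere polynomial} is a function $P(u)=P[\mm(u)]$, where $P[\,\cdot\,]$ is linear on $\CC^+$. Since $e^{u+s\hat\omega}=e^u(1+s\hat\omega)$, it is affine on every line $u+\mathbb R\hat\omega$.

\begin{theorem}\label{hull}
Let $P$ be a Monge--Amp\`ere polynomial and let $Y$ be a connected component of
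\[
\{u\in\CC^1:\ P(u)=p,\ dP_u\text{ is indefinite}\}.
\]
Then the convex hull of $\mm(Y)$ is the whole hyperplane $\{w\in\CC^+:P[w]=p\}$.
\end{theorem}

\begin{proof}
It suffices to show that a Monge--Amp\`ere polynomial $P'$ which is bounded below on $Y$ is a multiple of $P$. Let $u\in Y$, and let $\omega$ be regular null for $dP_u$. On the line $u+\mathbb R\hat\omega$ the polynomial $P$ is constant, and $\omega$ remains regular null by \eqref{null}. So the whole line lies in $Y$. As $P'$ is affine and bounded below on it, $dP'_u(\hat\omega)=0$. By Lemma \ref{span}, $dP'_u$ vanishes on $T_uY$. Hence $P'$ equals a constant $p'$ on $Y$.

The polynomial $P-p$ is irreducible. Indeed, let $P-p=F_1F_2$. On each line $u+\mathbb R\hat\omega$ with $P(u)\neq p$ one of the factors is constant. Thus $dF_1(\hat\omega)\,dF_2(\hat\omega)$ vanishes identically in $(u,\omega)$, and one factor is constant everywhere.

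Since $Y$ is an open piece of the smooth real zero set of $P-p$, it follows that $P'-p'=G\cdot(P-p)$ for a polynomial $G$. On a generic line $u+\mathbb R\hat\omega$ the degree of $P$ is one and that of $P'$ is at most one. So $dG(\hat\omega)\equiv0$, and $G$ is constant.
\end{proof}

The next statement is a variant of the fundamental lemma of convex integration \cite[\S2.4.1]{Gromov}. We write $\langle\,\cdot\,\rangle$ for the average over $\theta\in S^1$.

\begin{lemma}\label{loops}
Let $H$ be a vector bundle over a neighborhood of a compact set $Z$ in a manifold. Let $P_x$ be a smooth field of Monge--Amp\`ere polynomials, and $w$ a smooth section of $\CC^+(H)$. Let $Y$ be an open subset of $\{(x,u):P_x(u)=P_x[w(x)],\ (dP_x)_u\neq0\}$ with a smooth section $u_*$. Assume that for each $x$ the image under $\mm$ of the component of $u_*(x)$ in $Y_x$ has a hyperplane as its convex hull. Then near $Z$ there is a smooth family of loops $u(x,\theta)\in Y_x$ with
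\[
\langle\mm(u(x,\cdot))\rangle=w(x).
\]
Moreover, for all $(P,w)$ close to $(P_x,w(x))$ there are nearby loops with $P(u)=P[w]$ and $\langle\mm(u)\rangle=w$, depending smoothly on $(x,P,w)$ and extending this family.
\end{lemma}

\begin{proof}
For a given $x_0$ choose a path in $Y_{x_0}$ starting at $u_*(x_0)$ whose image under $\mm$ surrounds $w(x_0)$, i.e. contains it in the interior of its convex hull relative to the hyperplane. Since $Y$ submerses onto the base, the path extends to nearby $x$. Traverse it forth and back, and shorten it to a constant as $x$ leaves a neighborhood of $x_0$. Concatenating finitely many such families gives loops $y(x,\cdot)$ surrounding $w(x)$ for all $x\in Z$. For nearby $(P,w)$, project them to $\{P=P[w]\}$ by the nearest point map.

On linear functions $l$ on $\ker P[\,\cdot\,]$, the function $l\mapsto\langle\exp l(\mm(y)-w)\rangle$ is proper and has positive definite Hessian. So its minimum point depends smoothly on the parameters. At this point the probability measure proportional to $\exp l(\mm(y)-w)\,d\theta$ has barycenter $w$. Reparametrize $y$ so that this measure becomes uniform.
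\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof_sec}

\subsection{Preliminaries}\label{prelim}
If a metric varies in the direction $h$, then for every test function $\varphi$
\begin{equation}\label{variation}
\int\varphi\;\delta(K_g\,dv_g)=-\frac1{2(k-1)!}\int *\bigl(h\cdot\Hess\varphi\cdot R^{k-1}\bigr)\,dv_g .
\end{equation}
This is the infinitesimal transgression formula (cf. \cite{Labbi}). The variation of the Pfaffian is the differential of the Pfaffian polarized with the variation of the connection form. The latter is, up to sign, half the covariant exterior derivative of $h$. Two integrations by parts and the second Bianchi identity give \eqref{variation}.

Let $t$ be a function without critical points on an open set, and $H=\ker dt$. We call its level sets \emph{leaves}. Let $\nn$ be their unit normal, $N=|dt|^{-1}$ and $\partial_t=N\nn$, so that $g=N^2dt^2+\gamma$. Let $\nabla$ and $\bar R$ be the connection and the curvature of the leaf metric $\gamma$, and $A=\partial_t\gamma/2N$. Then
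\begin{equation}\label{gauss}
Q:=R|_H=\bar R-\tfrac12A^2,\qquad \Hess\varphi|_H=\nabla^2\varphi+(\nn\varphi)A .
\end{equation}
With $c_i=(-\frac12)^i/(i!\,(k-1-i)!)$ put
\[
\Phi(A)=*\sum_{i=0}^{k-1}\frac{c_i}{2i+1}\bar R^{k-1-i}A^{2i+1},\qquad
T(A)=\sum_{i=0}^{k-1}\frac{c_i}{2i-1}\bar R^{k-1-i}A^{2i}\in\CC^{d-1}(H).
\]
Here $\Phi$ is Chern's boundary polynomial. It is a Monge--Amp\`ere polynomial in $A$, and $d\Phi_A$ is the form $E$ of the tensor $\bar R-\frac12A^2$.

\begin{lemma}\label{slice}
For every test function $\varphi$,
\[
\int\varphi K_g\,dv_g=\int\Bigl(\Phi(A)\,\nn\varphi+*\bigl(T(A)\,\nabla^2\varphi\bigr)\Bigr)dv_g .
\]
\end{lemma}

\begin{proof}
Let $I(s)$ be the left-hand side for $g_s=s^{-2}N^2dt^2+\gamma$. This metric has normal $s\nn$, second fundamental form $sA$ and volume element $dv_g/s$. By \eqref{variation} and \eqref{gauss},
\[
I'(s)=\frac1{(k-1)!}\int*\Bigl(\bigl(s^{-2}\nabla^2\varphi+(\nn\varphi)A\bigr)\bigl(\bar R-\tfrac12s^2A^2\bigr)^{k-1}\Bigr)dv_g .
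\]
Since $K_{g_s}$ is a Laurent polynomial in $s^2$, the function $I(s)$ is an odd Laurent polynomial. So it is obtained from $I'$ by termwise integration, with no constant term.
\end{proof}

From now on all metrics have volume element $\mu$, so their variations are traceless. Divergences and adjoints refer to $\mu$. Let $\psi$ be a function vanishing at a point, with $d\psi=\xi$ there. Adding $-\psi^2S$ to the metric changes $R$ at that point by $\xi$-dependent term $\hat\xi S$. Since $\hat\xi\hat\xi=0$, every such term is obtained with a traceless $S$. In particular, second derivatives of metrics with volume element $\mu$ realize all curvature tensors.

\subsection{Ampleness of the relation $\mathfrak H$}\label{ampleH}

\begin{proposition}\label{H_ample}
The relation $\mathfrak H$ is open and ample.
\end{proposition}

\begin{proof}
Openness is clear. On a principal subspace $R|_H$ takes the values $Q+\hat\zeta S$, where $\zeta=\xi|_H$ and $S\in\CC^1(H)$. Their forms $E_S$ depend affinely on $S$, because $\hat\zeta\hat\zeta=0$. So it suffices to show that each component $Y$ of $\{S:E_S\text{ is indefinite}\}$ has full convex hull.

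Suppose that a linear function $l\ne0$ is bounded below on $Y$. By \eqref{null}, the contraction of the quadratic form $E_S$ with any $\omega$ does not change along $S+\mathbb R\hat\omega$. If $S\in Y$ and $\omega$ is regular null, this line therefore lies in $Y$, and $l(\hat\omega)=0$. By Lemma \ref{span}, $E_S=a(S)\,l$ on $Y$, and hence everywhere, with an affine function $a$. The same invariance gives $da(\hat\omega)=0$ for all $\omega$ outside the kernel of the quadratic form $l$. So $E_S$ is constant and $Y=\CC^1$, a contradiction.
\end{proof}

Fix a Morse function $t$. By Proposition \ref{formal} and Theorem \ref{gromov} there is a metric $g$, as close to $g_0$ as we wish, which satisfies $\mathfrak H$ on $M\setminus\Sigma$ and has the properties of Proposition \ref{formal} near $\Sigma$.

Choose disjoint closed balls around the points of $\Sigma$, so small that on slightly larger balls:
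\begin{itemize}
\item these properties hold, and $\Hess t$ is nondegenerate;
\item the linearized equation $DK_g(h)=e$ has a smooth traceless solution for every smooth $e$.
\end{itemize}
The second requirement can be met because $\hat\xi R^{k-1}\neq0$ for $\xi\neq0$. Thus $DK_g\,DK_g^*$ is strongly elliptic, and its Dirichlet problem on a small ball is uniquely solvable. Let $U$ be the complement of the closed balls. It is open and connected.

\subsection{The degenerate set and its codimension}\label{codim_sec}
The last stage of the proof needs two further open conditions.

\begin{definition}
A pair $(\bar R,A)\in\CC^2(H)\times\CC^1(H)$ is \emph{admissible} if $Q=\bar R-\frac12A^2$ is hyperbolic and
\begin{equation}\label{adm}
\hat\eta\,Q^j\neq0\quad\text{for all }\eta\in H^*\setminus\{0\},\qquad\qquad AQ^j\ne0 .
\end{equation}
\end{definition}

For $n=4$ condition \eqref{adm} just says that $A\ne0$. For larger $n$ we use the following estimate, proved in Appendix \ref{appB}.

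\begin{lemma}\label{codim}
For $j\ge1$ the cone $\{Q\in\CC^2(\mathbb C^{2j+2}):Q^j=0\}$ has codimension at least $4j+7$.
\end{lemma}

\begin{lemma}\label{thin}
\begin{enumerate}
\item The pairs violating \eqref{adm} form a semialgebraic set of codimension greater than $n$.
\item For fixed $\bar R$, the forms $A$ violating \eqref{adm} form a set of codimension at least $3$.
\item If $Q$ is hyperbolic and $\rank A\ge d-1$, then $AQ^j\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition $A=0$ has codimension $k(2k-1)>n$, so we may assume $j\ge1$.

(1) Use $(Q,A)$ as coordinates. For fixed $\eta$ the equation $\hat\eta Q^j=0$ has codimension at least $4j+7$, by \eqref{null} and Lemma \ref{codim}. Letting $[\eta]$ vary leaves codimension at least $2j+5>n$. The $\mathrm{GL}$-orbit of any $A\neq0$ has a rank one form in its closure. By semicontinuity of the dimension of complex cones, $\{Q:AQ^j=0\}$ also has codimension at least $4j+7$.

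(2) Let $X$ be the complex variety of those $A$ for which $S\mapsto S(\bar R-\frac12A^2)^j$ is not injective on $\CC^1$. At its points at infinity $S\mapsto SA^{d-3}$ is not injective. We claim that this forces $\rank A\le d-2$, a condition of codimension $3$. Then $X$ has codimension at least $3$ as well.

Indeed, let $A=\mathrm{diag}(a_1,\dots,a_d)$ with $a_1=\dots=a_{d-1}=1$, and let $SA^{d-3}=0$. Any two indices are avoided by some $d-3$ indices smaller than $d$, so the off-diagonal entries of $S$ vanish. The diagonal entries satisfy $\sum_{c\in I}S_{cc}\prod_{i\in I\setminus c}a_i=0$ whenever $|I|=d-2$. The sets $I\not\ni d$ give $S_{cc}=0$ for $c<d$, and then $S_{dd}=0$.

(3) Let $a\in\mathfrak{gl}(H)$ act as a derivation on the first factor of double forms. If $AQ^j=0$, then
\[
0=a(AQ^{j+1})=(aA)Q^{j+1}+(j+1)AQ^j(aQ)=(aA)Q^{j+1}.
\]
As $a$ is arbitrary, the matrix product of $A$ and $E$ is zero. This is impossible, since $\rank E\ge2$.
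\end{proof}

On the punctured balls $A=\Hess t|_H/|dt|$ has rank at least $d-1$. So $(\bar R,A)$ is admissible there.

\subsection{The averaged equation}\label{relaxed_sec}
For a function $q$ and a section $\tau$ of $\CC^{d-1}(H)$, both vanishing outside $U$, define a function $\mathsf K(g,q,\tau)$ by
\[
\int\varphi\,\mathsf K(g,q,\tau)\,\mu=\int\bigl(\varphi K_g+q\,\nn\varphi+*(\tau\nabla^2\varphi)\bigr)\mu .
\]
By Lemma \ref{slice}, this is what $K_g$ becomes when $\Phi$ and $T$ are increased by $q$ and $\tau$.

\begin{proposition}\label{relaxed}
After a $C^1$-small change of $t$ away from $\Sigma$, and a small change of $g$ on a compact subset of $U$, there are $q$, $\tau$ and a section $u_*$ of $\CC^1(H)$, all compactly supported in $U$, such that:
\begin{enumerate}
\item $\mathsf K(g,q,\tau)=f$;
\item on $M\setminus\Sigma$ the pair $(\bar R,A+u_*)$ is admissible, and $\Phi(A+u_*)=\Phi(A)+q$;
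\item for every vector field $Y$ tangent to $H$ with compact support in $U$, there is a compactly supported $\tau'$ with $\mathsf K(g,0,\tau')-K_g=\dv Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{box} is a chart $I\times D\subset U$ with coordinates $(t,y)$, where $D$ is a ball. Let $Y$ be a vector field with compact support in a box, and with zero flux through every $\{t\}\times D$. Then the $t$-component of $Y\mu$ is the divergence in $y$ of a compactly supported field. Hence
\begin{equation}\label{transport}
\dv Y=\dv Y'\quad\text{for some $Y'$ tangent to $H$, with compact support in the box.}
\end{equation}

\emph{Step 1: boxes.} By Lemma \ref{thin}(1) and Thom transversality, a small perturbation of $g$ with compact support in $U$ makes $(\bar R,A)$ admissible everywhere. By \eqref{GBC} and the connectedness of $U$, we have $f-K_g=\dv Y$ with $Y$ compactly supported in $U$.

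At each point $Q^j\neq0$. So there are $\omega_1,\omega_2\in H^*$ and $S\in\CC^1$ with
\[
E_1:=E(\hat\omega_1)>0>E_2:=E(\hat\omega_2),\qquad\hat\omega_1\hat\omega_2SQ^j\neq0 .
\]
Cover the support of $Y$ by finitely many boxes $I_i\times D_i$. We take each of them relatively compact in a box $I_i'\times D_i'$, on whose closure such $\omega_1,\omega_2,S$ can be chosen with constant coefficients. Choose $y_i^\pm\in D_i$ so that the arcs $\overline{I_i'}\times\{y_i^\pm\}$ are pairwise disjoint, and surround them by disjoint thin boxes $I_i'\times D_i^\pm$, called \emph{tubes}.

\emph{Step 2: changing the level of $\Phi$.} Put $a=-*(\hat\omega_1\hat\omega_2AQ^j)/j!$. Then
\[
\Phi(A+s_1\hat\omega_1+s_2\hat\omega_2)-\Phi(A)=E_1s_1+E_2s_2+as_1s_2 .
\]
Suppose $\pm a<0$, and take $s_1=-s_2=\pm s$ with $s\geq0$. The new values of $E_1$ and $E_2$ are $E_1+|a|s>0$ and $E_2-|a|s<0$, and $\Phi$ changes by $\pm((E_1-E_2)s+|a|s^2)$. Thus, where $\pm a<0$, we can change $\Phi$ by any amount $q$ with $\pm q\ge0$, smoothly in $q$ and without losing hyperbolicity.

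We arrange that $\pm a<0$ on $\overline{I_i}\times\{y_i^\pm\}$. Taking $y_i^\pm$ as the origin, replace $t$ by $t+C\,c(t)\varrho(y/r)S(y,y)$. Here $c$ and $\varrho$ are cutoff functions, equal to $1$ near $\overline{I_i}$ and near $0$, and $c$ is supported in $I_i'$. On the arc this keeps $dt$ and $Q$, and adds to $A$ a multiple of $CS$. So a suitable constant $C$ gives the required sign. As $r\to0$ the change tends to zero in $C^1$. Hence hyperbolicity and the signs of $E_1,E_2$ are preserved, and admissibility is preserved except near the axes of the tubes. The new function is the old one composed with a diffeomorphism close to the identity, and we transport the boxes by this diffeomorphism.

\emph{Step 3: property (3).} Let $r>2n$. We claim that after a further $C^\infty$-small perturbation of $t$ near $\overline U$, the map $v\mapsto(\iota_v\nabla^i\bar R)_{1\le i\le r}$ is injective on $H$ at every point of $\overline U$. Here $v$ is inserted into a slot of $\bar R$.

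For generic $t$ the form $A$ vanishes nowhere. Let $A\neq0$ and $v\ne0$. Changing the $(i+2)$-jet of $t$ by $\omega^{i+2}$ changes $\iota_v\nabla^i\bar R$ by a nonzero multiple of $\omega^{\otimes i}\otimes\iota_v(\hat\omega A)$, and does not affect the lower derivatives of $\bar R$. This change is nonzero if $\omega(v)=1$ and $\omega(v')=0$, where $v'$ is independent of $v$ and $A(v',v')\neq0$. So for fixed $v$ we have at least $r$ independent conditions on the jet of $t$. The claim follows from transversality. The open conditions of Step 2 persist, with the boxes transported again.

By the Ricci identity and induction on $i$, each $\iota_{\nabla\varphi}\nabla^i\bar R$ is obtained from $\nabla^2\varphi$ by a leafwise differential operator. By the claim, $\nabla\varphi=\mathcal P(\nabla^2\varphi)$ on $U$ for such an operator $\mathcal P$. Taking adjoints gives (3).

\emph{Step 4: solving the equation.} Split $Y=\sum Y_i$ with $Y_i$ supported in $I_i\times D_i$. Write the flux of $Y_i$, a function of $t$, as a difference of two nonnegative smooth functions with compact support in $I_i$. Multiplying them by bump functions concentrated near $y_i^\pm$, we obtain $q_i$ such that $Y_i+q_i\nn$ has zero flux and $q_i$ has the sign allowed by Step 2 in each tube. Put $q=\sum q_i$. Since $\mathsf K(g,q,0)-K_g=-\dv(q\nn)$, property (1) follows from \eqref{transport} and (3). Step 2 gives $u_*$. It satisfies (2), except that \eqref{adm} may fail on a compact set near the axes of the tubes.

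\emph{Step 5: restoring admissibility.} Keep $u_*$ and $\tau$ fixed. By Lemma \ref{thin}(1), a $C^\infty$-small perturbation of $g$ near the axes makes $(\bar R,A+u_*)$ admissible everywhere. Property (3) persists. Redefine $q=\Phi(A+u_*)-\Phi(A)$.

By \eqref{variation}, the error in (1) is now the divergence of a small vector field supported near the axes. Cancel its flux by adding to $q$ a function of $t$ times a fixed bump function in the outer part of each tube. Then remove the rest by \eqref{transport} and (3). In the outer parts $g$ was not changed, $u_*=0$, and $(\bar R,A)$ is admissible with a margin independent of the perturbation. Since $d\Phi\ne0$, a small $u_*$ realizes the added amount there.
\end{proof}

\subsection{Solutions to infinite order}\label{formal_sec}
Choose a function $\chi\colon M\to[0,1]$ equal to $1$ near $\overline U$ and to $0$ near $\Sigma$. Consider the Monge--Amp\`ere polynomials
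\[
P_x(u)=\chi^{-1}\bigl(\Phi(A+\chi u)-\Phi(A)\bigr).
\]
They extend smoothly by $P_x(u)=E(u)$ where $\chi=0$.

There is a unique section $w$ of $\CC^{d-1}\oplus\CC^d$ such that replacing $e^A$ by $e^A(1+w)$ increases $T$ by $\tau$ and $\Phi$ by $q$. Indeed, the coefficients of $A^{d-1}$ in $T$ and of $A^d$ in $\Phi$ are nonzero constants. The section $w$ vanishes outside $U$, and $P_x[w]=q$.

Let $Y_x$ be the set of $u$ such that $P_x(u)=q(x)$ and $(\bar R,A+\chi u)$ is admissible. If $\chi(x)=0$, this is the hyperplane $E^\perp$. If $\chi(x)>0$, then by Lemma \ref{thin}(2) it is the hypersurface of Theorem \ref{hull} with a closed subset of codimension at least two removed. In both cases each component of $Y_x$ is dense in a component to which Theorem \ref{hull} applies. So Lemma \ref{loops} gives loops $u(x,\theta)\in Y_x$ near the support of $\chi$ with $\langle e^u\rangle=1+w$. As $w=0$ where $\chi\neq1$, also $\langle e^{\chi u}\rangle=1+w$. Since $d-1\geq2$, we obtain
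\begin{equation}\label{moments}
\langle u\rangle=0,\qquad\Phi(A+\chi u)=\Phi(A)+q,\qquad\langle T(A+\chi u)\rangle=T(A)+\tau .
\end{equation}
By the last assertion of Lemma \ref{loops}, such loops are defined for all data $\mathbf d=(g,q,\tau)$ near the given data $\mathbf d_0$, and depend smoothly on them.

Let $V(x,\theta)$ be the primitive of $2N\chi u$ in $\theta$ with zero average. Let $V'(x,\theta)$ be any smooth section of $\CC^1(H)$ vanishing outside the support of $\chi$. For small $\eps>0$ define a metric $G_\eps[\mathbf d,V']$ as follows. It has the same normal lines to the leaves as $g$, the volume element $\mu$, and the leaf metric
\[
\gamma+\eps V(x,t/\eps)+\eps^2V'(x,t/\eps).
\]
Its leaf curvature is $\bar R+O(\eps)$ and its second fundamental form is $A+\chi u+O(\eps)$. Both have bounded leafwise derivatives of all orders.

Compute its Gauss--Bonnet--Chern curvature by Lemma \ref{slice}, with $\partial_t$ replaced by $\partial_t+\eps^{-1}\partial_\theta$. The term of order $\eps^{-1}$ is a multiple of $\partial_\theta\Phi(A+\chi u)=0$. Hence this curvature equals $\mathcal K(x,t/\eps,\eps)$, where $\mathcal K=\mathcal K[\mathbf d,V']$ is smooth up to $\eps=0$. By \eqref{moments},
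\begin{equation}\label{K0}
\mathcal K|_{\eps=0}=\mathcal K_0[\mathbf d]-\frac1{2N^2}\partial_\theta\bigl(E_\theta(\partial_\theta V')\bigr),\qquad\langle\mathcal K_0[\mathbf d]\rangle=\mathsf K(\mathbf d),
\end{equation}
where $E_\theta=d\Phi_{A+\chi u}\neq0$. The two parts of \eqref{K0} can be prescribed as follows.

\begin{lemma}\label{linear}
\begin{enumerate}
\item Every $e\in C^\infty(M)$ with zero integral is in the image of the derivative of $\mathsf K$ at $\mathbf d_0$.
\item If $\langle r\rangle=0$, then $\partial_\theta(E_\theta(\partial_\theta V'))=r$ has a smooth solution, vanishing for those $x$ for which $r$ does.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Solve $DK_g(h)=e$ near the closed balls and extend $h$ to $M$. What remains of $e$ has zero integral and compact support in $U$, so it is the divergence of a compactly supported field. Its normal part is produced by $q$, and its tangential part by $\tau$, using Proposition \ref{relaxed}(3).

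(2) Identify $E_\theta$ with an element of $\CC^1$ by the metric, and let $\pi_\theta$ be the orthogonal projection onto $E_\theta^\perp$. Let $\rho$ be the primitive of $r$ with zero average. We seek
\[
\partial_\theta V'=(\rho+c)E_\theta/|E_\theta|^2+\pi_\theta S
\]
with $c$ and $S$ independent of $\theta$, and need the right-hand side to have zero average. It suffices that the linear map $(c,S)\mapsto\langle cE_\theta/|E_\theta|^2+\pi_\theta S\rangle$ be onto. If $S'\neq0$ were orthogonal to its image, then $\langle|\pi_\theta S'|^2\rangle=0$. So $E_\theta=a(\theta)S'$ with $a$ nowhere zero, and $\langle1/a\rangle=0$, which is absurd.
\end{proof}

\begin{proposition}\label{approx}
There are $\mathbf d(\eps)$ and $V'(\eps)$, smooth up to $\eps=0$ and with $\mathbf d(0)=\mathbf d_0$, such that the metrics $g_\eps=G_\eps[\mathbf d(\eps),V'(\eps)]$ satisfy $\|K_{g_\eps}-f\|_{C^0}=O(\eps^m)$ for every $m$.
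\end{proposition}

\begin{proof}
By \eqref{K0} and Lemma \ref{linear}(2) we can choose $V'(0)$ so that $\mathcal K=f+O(\eps)$. Suppose that $\mathcal K=f+\eps^ie(x,\theta)+O(\eps^{i+1})$ with $i\geq1$. Letting $\eps\to0$ in \eqref{GBC} shows that $\langle e\rangle$ has zero integral. By Lemma \ref{linear}(1), a change of $\mathbf d$ of order $\eps^i$ removes $\langle e\rangle$. The remaining coefficient of $\eps^i$ has zero average and vanishes outside the support of $\chi$. By Lemma \ref{linear}(2), a change of $V'$ of order $\eps^i$ removes it. Finally apply Borel's lemma, writing metrics as $g\exp h$ with $h$ traceless.
\end{proof}

Note that $g_\eps\to g$ uniformly and $\|g_\eps\|_{C^{i+1}}=O(\eps^{-i})$. On compact subsets of $M\setminus\Sigma$ the pairs $(\bar R,A)$ of $g_\eps$ stay in a compact set of admissible pairs. Near $\Sigma$ the metrics $g_\eps$ converge smoothly.

\subsection{A polynomial estimate}\label{gap_sec}
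The metrics $g_\eps$ degenerate as $\eps\to0$, and the linearized equation need not be elliptic. We will use instead the quadratic part of the equation, which is governed by the operator
\[
\NN_g\varphi=\Hess\varphi\cdot R^j\in\CC^{n-3}.
\]
Through the perfect pairing, its adjoint $\NN_g^*$ acts on sections of $\CC^3$.

\begin{proposition}\label{gap}
There is $C$ such that $\|\varphi\|_{H^2}\le\eps^{-C}\|\NN_{g_\eps}\varphi\|_{L^2}$ for all small $\eps$ and all $\varphi$ with zero integral.
\end{proposition}

\begin{proof}
Write $\NN=\NN_{g_\eps}$. Every hyperplane $\ker\xi$ contains a hyperplane of $H$. By \eqref{null}, \eqref{adm} and Proposition \ref{formal}(2), we get $|\hat\xi R^j|\ge c|\xi|^2$ uniformly. So $\NN^*\NN$ is elliptic, and the constants in its elliptic estimates are bounded by powers of $\eps^{-1}$. It remains to bound its lowest eigenvalue on functions with zero integral from below by a power of $\eps$.

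If there is no such bound, there are eigenfunctions $\varphi=\varphi_\eps$, for a sequence $\eps\to0$, with $\|d\varphi\|_{L^2}=1$ and $\|\NN\varphi\|_{L^2}=O(\eps^m)$ for all $m$. By the elliptic estimates and interpolation, the same decay holds for $\|\NN\varphi\|_{H^1}$. We may assume that $\varphi\to\varphi_0$ in $L^2$.

We first show that $\varphi_0=0$. Let $e$ be smooth with zero integral, and choose $\mathbf d'$ with $D\mathsf K(\mathbf d')=e$ by Lemma \ref{linear}(1). Let $h_\eps$ be the derivative of $G_\eps$ at $(\mathbf d(\eps),V'(\eps))$ in the direction $\mathbf d'$. It is bounded, and by \eqref{K0} the functions $DK_{g_\eps}(h_\eps)$ converge weakly in $L^2$ to $e$. Since $R=O(\eps^{-1})$, formula \eqref{variation} gives
\[
\int\varphi_0\,e\,\mu=-\frac1{2(k-1)!}\lim\int*(h_\eps R\,\NN\varphi)\,\mu=0 .
\]
Thus $\varphi_0$ is constant, hence zero.

We now show that $d\varphi\to0$ in $L^2$, which is a contradiction. Near $\Sigma$ this follows from the interior elliptic estimate. Elsewhere work in charts $(t,y)$, shrinking them when necessary, and put $\psi=\nn\varphi$. By \eqref{gauss},
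\begin{equation}\label{tangential}
\nabla^2\varphi\cdot Q^j+\psi\,AQ^j=\NN\varphi|_H .
\end{equation}
By \eqref{adm}, on each leaf this system for $\varphi$ has uniformly injective symbol, and its coefficients are bounded with all leafwise derivatives. So $\varphi$ is bounded in $L^2_tH^2_y$.

Next insert $\nn$ into the first factor of $\NN\varphi$ and restrict to $H$. The result is $(1\otimes\nabla\psi)Q^j$ plus terms in $\nabla^2\varphi$ and $d\varphi$. The coefficients of these terms are bounded, by the Codazzi equation. By \eqref{adm} the map $\eta\mapsto(1\otimes\eta)Q^j$ is uniformly injective, so $\psi$ is bounded in $L^2_tH^1_y$.

Then \eqref{tangential} shows that $\varphi$ is bounded in $L^2_tH^3_y$. By interpolation $\varphi\to0$ in $L^2_tH^2_y$. Finally $\psi\to0$ by \eqref{tangential}, because $|AQ^j|$ is bounded below.
\end{proof}

\subsection{From approximate to exact solutions}\label{exact_sec}
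Fix a large constant $c$. For small $\eps$, every metric $g$ with $\|g-g_\eps\|_{C^2}\le3\eps^c$ still satisfies the estimate of Proposition \ref{gap}, up to a factor $2$. Its tensor $R^{k-1}$ is $O(\eps^{1-k})$ and differs from that of $g_\eps$ by $O(\eps)$. For such $g$ put
\[
E_\xi(S)=*(\hat\xi SR^{k-1})/(k-1)!.
\]

We introduce a finite set of waves. Cover $M$ by finitely many charts $(x^0,\dots,x^d)$. Each of them either lies in a neighborhood of $\Sigma$ where $\chi=0$, or stays away from $\Sigma$ and has $x^0=t$. In each chart consider the covectors
\[
\xi=d(x^0+\eps^kl),\qquad l\in\{0,\ \pm x^a,\ x^a+x^{a'}\},\quad 1\le a,a'\le d .
\]
The forms $\hat\xi$ span $\CC^1$, with coefficients $O(\eps^{-2k})$. The restrictions of the quadratic forms $E_\xi$ to the span of $dx^1,\dots,dx^d$ stay in a fixed compact set of indefinite forms. By Lemma \ref{span} and the use of cutoffs, near this compact set there are finitely many smooth functions $\omega_i(E)$, with values isotropic for $E$, such that the $\hat\omega_i(E)$ span $E^\perp$.

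Number the triples (chart, $l$, $i$) by $\alpha=1,2,\dots$, and put
\[
\phi_\alpha=\kappa^\alpha(x^0+\eps^kl),\qquad\xi_\alpha=d\phi_\alpha ,
\]
where $\kappa$ is a large number. Let $u_\alpha$ be $\hat\omega_i(E_\xi)$, made traceless by adding a multiple of $\hat\xi_\alpha$, and multiplied by a cutoff function of the chart. The interiors of the sets where the cutoffs equal $1$ are to cover $M$. The waves have three properties.

\begin{itemize}
\item[(W1)] $E_{\xi_\alpha}(u_\alpha)=0$ and $\hat\xi_\alpha u_\alpha^2=0$.
\item[(W2)] Every section $W$ of $\CC^3$ equals $\sum\hat\xi_\alpha u_\alpha u'_\alpha$. Here the $u'_\alpha$ are traceless, supported in their charts, pointwise linear in $W$, and $E_{\xi_\alpha}(u'_\alpha)=0$.
\item[(W3)] Let $\xi=\sum\nu_\alpha\xi_\alpha$ be a nontrivial combination of waves defined at a point, with integers $|\nu_\alpha|\le B$. If $\kappa/B$ is large enough, then $|\xi|\geq1$ and $|E_\xi|\ge c'|\xi|^2$, with $c'>0$ independent of $B$ and $\eps$.
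\end{itemize}
The first is clear. The second follows from Lemma \ref{span}, since $\CC^3=\sum\hat\xi\,\CC^2$. In (W3) the last nonzero term dominates the sum. Near $\Sigma$ this suffices, by Proposition \ref{formal}(2). Elsewhere $\xi$ is a multiple of $dt+O(\eps^k)$, uniformly in $B$.

\begin{lemma}\label{step}
There are $b\ge2$ and numbers $\lambda(m)$, for integers $m\ge21b$, all independent of the small $\eps$, with the following property. Let $\lambda\ge\max(\lambda(m),\eps^{-c})$ and $L=\lambda^b$, and suppose that
\[
\|g-g_\eps\|_{C^2}\le2\eps^c,\qquad\|g\|_{C^{2m}}\le\lambda^{2m+1},\qquad\|K_g-f\|_{C^0}\le\lambda^{-m}.
\]
Then there is a smooth metric $g'$ with volume element $\mu$ such that
\[
\|g'-g\|_{C^i}\le\lambda^{-1}\ \ (i\le m/4b),\qquad\|g'\|_{C^i}\le L^{i+1}\ \ (i\le2m+2),\qquad\|K_{g'}-f\|_{C^0}\le L^{-m-1}.
\]
\end{lemma}

\begin{proof}
Constants may depend on $m$ and on the order of a derivative. They are absorbed at the end by taking $\lambda(m)$ large. We take $c$ so large that the fixed powers of $\eps^{-1}$ occurring below are at most $\lambda$.

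\emph{Smoothing.} Apply to $g$ a Nash smoothing operator at frequency $\lambda^2$, and restore the volume element by a conformal factor. This changes $g$ by $O(\lambda^{4i+1-2m})$ in $C^i$ for $i\le m/4b$. Denote the result again by $g$. Now $\|g\|_{C^{i+2}}\le C_i\eps^{-1}\lambda^{2i}$ for all $i$, and $|K_g-f|\le2\lambda^{-m}$. By interpolation,
\begin{equation}\label{error}
\|K_g-f\|_{C^i}\le C_i\lambda^{-m+4i}\quad\text{for all }i .
\end{equation}

\emph{Notation.} We seek $g'=g\exp h$, where $h$ is a real traceless trigonometric polynomial $\sum_{\nu\ne0}h_\nu(x)e^{\mathrm i\nu\cdot\theta}$ evaluated at $\theta_\alpha=L\phi_\alpha$. The coefficient $h_\nu$ will be supported in the charts of those $\alpha$ with $\nu_\alpha\neq0$. All operations below preserve this property.

In this proof $O(a)$ denotes a trigonometric polynomial whose coefficients have $C^i$-norms at most $C_ia\lambda^{4i}$ for all $i$, and $\langle\,\cdot\,\rangle$ denotes its constant term in $\theta$. Put
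\[
\delta^2=\lambda^{-m}L,\qquad h^0=\delta L^{-1}\sum u_\alpha\cos\theta_\alpha .
\]
Thus $\delta\le L^{-10}$. We will always have $h=O(\delta/L)$. So we may replace $K_{g\exp h}$ by its Taylor polynomial of degree $m+2$ in the $2$-jet of $h$, with an error less than $L^{-m-2}$. We will make a number of corrections that depends only on $m$. Hence all degrees in $\theta$ are bounded by some $B=B(m)$, and we choose $\kappa$ according to (W3).

Let $\Lambda$ be a sufficiently large power of $\lambda$, with exponent independent of $m$ and $b$. Then choose $b$ so that $\Lambda\le L^{1/20}$. If a function $e(x)=O(a)$ has zero integral, we can solve $\NN_g^*\NN_g\varphi=e$. By Proposition \ref{gap} and differentiation of the equation, $\varphi$ is $O(a)$ up to a fixed power of $\lambda$. Together with (W2), this gives
\begin{equation}\label{solve}
e=\NN_g^*\sum\hat\xi_\alpha u_\alpha u'_\alpha,\qquad u'_\alpha=O(a\Lambda),\qquad E_{\xi_\alpha}(u_\alpha')=0 .
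\end{equation}

\emph{Two formulas.} Let $h=sh^0+O(\rho)$, with $0\le s\le1$ and $0\le\rho\le\delta L^{-3/2}$. Let $K'$ be the derivative of $K_{g\exp h}$ in a direction $h'=O(a)$ with $\langle h'\rangle=0$. Then
\begin{align}
K'&=\frac{L^2}2\sum_\nu E_{\nu\cdot\xi}(h'_\nu)e^{\mathrm i\nu\cdot\theta}+O(aL\Lambda),\label{osc}\\
\langle K'\rangle&=-\frac{s\delta L}{4\,j!}\,\NN_g^*\Bigl\langle h'\sum\hat\xi_\alpha u_\alpha\cos\theta_\alpha\Bigr\rangle+O\bigl(a\Lambda(\delta+\rho L^2)\bigr).\label{mean}
\end{align}
Both follow from \eqref{variation} for the metric $g\exp h$. Indeed, up to fixed powers of $\lambda$ in the remainders, the variation of this metric is $h'+O(a\delta/L)$, its connection differs from that of $g$ by $O(\delta)$, and its curvature tensor is
\[
R+\frac{s\delta L}2\sum\hat\xi_\alpha u_\alpha\cos\theta_\alpha+O(\delta+\rho L^2).
\]
In \eqref{osc} the main term arises when both derivatives fall on the exponential. For \eqref{mean}, note that \eqref{variation} expresses $K'$ as a double divergence with respect to $g$, plus the divergence of a term containing the difference of the connections. Taking the constant term commutes with these divergences, so they produce no factor $L$. The product $h'R^{k-1}$ has no constant term, and the next term is the one displayed. In particular $\langle K'\rangle=O(a\delta L\Lambda)$.

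The effect of a finite correction is found by integrating \eqref{osc} and \eqref{mean} along a segment.

\emph{Two corrections.} (A) Suppose that the nonconstant part of the error is $O(a)$. By (W3) we cancel it with the main term of \eqref{osc}, using $h'=O(a\Lambda L^{-2})$. The new nonconstant part is $O(a\Lambda^2/L)$, and the constant term changes by $O(a\delta\Lambda^2/L)$.

(B) Suppose that the constant term of the error is $O(\delta\eta)$, up to an additive number. By \eqref{GBC} and nonstationary phase, its mean value over $M$ is at most $CL^{-m-2}$. We leave this mean value uncorrected. By \eqref{solve} we cancel the rest with the main term of \eqref{mean} for $s=1$, using
\[
h'=L^{-1}\sum u'_\alpha\cos\theta_\alpha=O(\eta\Lambda/L).
\]
The new constant term is $O(\delta\eta\Lambda^2L^{-1/2})$, up to that number. The main term of \eqref{osc} vanishes for this $h'$, so the nonconstant part changes by $O(\eta\Lambda^2)$.

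\emph{Conclusion.} Start with $h=h^0$. By (W1) the main terms of \eqref{osc} and \eqref{mean} vanish along the segment from $0$ to $h^0$. With \eqref{error}, the error has constant term $O(\delta^2\Lambda/L)$ and nonconstant part $O(\delta\Lambda)$. After (A) these are $O(\delta\eta)$ and $O(\eta)$, where $\eta=\delta L^{-3/4}$.

Applying (B) and then (A) replaces $\eta$ by $\eta L^{-1/4}$. All corrections are $O(\delta L^{-3/2})$, as required for the two formulas. After $4(m+2)$ rounds the error is at most $CL^{-m-2}$. Finally $\|h\|_{C^i}\le C_i\delta L^{i-1}$, which gives the other two estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an integer $m_0\ge21b$, and put $\lambda_0=\eps^{-c}$ and $\lambda_{l+1}=\lambda_l^b$. By Proposition \ref{approx}, for small $\eps$ the metric $g^{(0)}=g_\eps$ satisfies the hypotheses of Lemma \ref{step} with $(\lambda_0,m_0)$. Fix such an $\eps$. Put $m_{l+1}=m_l+1$ if $\lambda_{l+1}\ge\lambda(m_l+1)$, and $m_{l+1}=m_l$ otherwise. Then $m_l\to\infty$.

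Since $\sum\lambda_l^{-1}\le2\eps^c$, Lemma \ref{step} can be applied indefinitely. It produces metrics $g^{(l)}$ satisfying its hypotheses with $(\lambda_l,m_l)$. They converge in every $C^i$. The limit is a smooth metric with volume element $\mu$ and curvature $f$. It lies within $2\eps^c$ of $g_\eps$, and is therefore as close to $g_0$ as we wish.
\end{proof}

\appendix

\section{Proof of Proposition \ref{formal}}\label{appA}

For a symmetric form $B$ on a Euclidean space, let $\sigma_i(B)$ be the $i$th elementary symmetric function of its eigenvalues. If $\gamma$ is the metric of $H$ and $Q=\gamma B$, then $E(\hat\omega)$ is a positive multiple of $\sigma_{k-1}(B|_{\ker\omega})$.

\subsection*{A model curvature tensor}
Write $\mathbb R^n=V_+\oplus V_-\oplus V_0$, with dimensions $2,2,2j$. Put $\alpha=2$ and $\beta=-2/(2j+1)$, so that $\alpha+\beta+j\alpha\beta=0$. Let $B$ be diagonal, equal to $\alpha$ on $V_+$ and to $\beta$ on $V_-$, and with the eigenvalues $1$ and $0$ on $V_0$, each of multiplicity $j$. Let $p_{ab}$ be the function $\sigma_{k-1}$ of the eigenvalues with the $a$th and the $b$th omitted. With $z=1-\alpha\beta j(j+1)/2>0$ one finds
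\[
\begin{array}{c|c|ccc|ccc}
\text{omitted}&\alpha,\beta&\alpha,\alpha&\alpha,1&\alpha,0&\beta,\beta&\beta,1&\beta,0\\ \hline
p_{ab}&0&\beta(2+j\beta)&\alpha\beta(1-\beta)&\beta z&\alpha(2+j\alpha)&\alpha\beta(1-\alpha)&\alpha z\\
\text{sign}&0&-&-&-&+&+&+
\end{array}
\]
and $\sigma_k(B)=\alpha\beta(1+z)<0$.

Let $S_\pm,S'_\pm$ be orthonormal bases of the traceless symmetric forms on $V_\pm$, and put
\[
W=S_+S_-+S'_+S'_-,\qquad R_s=gB+sW .
\]
The product of $W$ with the metric of $V_+$ or of $V_-$ is zero. The form $W^2$ is a positive top-degree form on $V_+\oplus V_-$, and the restriction of $(gB)^j$ to $V_0$ is a positive top-degree form. Hence $*R_s^k=(k!)^2\sigma_k(B)+c\,s^2$ with $c>0$. As $s>0$ varies, this number is negative, zero and positive.

For a unit covector $\xi$ consider the quadratic form $\omega\mapsto*(\hat\xi\hat\omega R_s^{k-1})$. For $s=0$ it is a positive multiple of $\sum_{a<b}p_{ab}(\xi_a\omega_b-\xi_b\omega_a)^2$. On $V_+$ the term with $W^2$ vanishes. The term linear in $W$ is traceless on $V_+$, and is nonzero there if $s\neq0$ and the component $\xi_-$ is nonzero. So the trace on $V_+=\mathrm{span}(e_1,e_2)$ is independent of $s$, and is a positive multiple of
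\begin{equation}\label{trace}
p_{12}|\xi_+|^2+2\sum_{b>2}p_{1b}\xi_b^2 .
\end{equation}
This is negative unless $\xi\in V_-$. In the same way the trace on $V_-$ is positive unless $\xi\in V_+$. If $\xi\in V_\mp$ and $s>0$, the form is traceless and nonzero on $V_\pm$. Thus for $s>0$ the restriction of $R_s$ to every hyperplane is hyperbolic.

\subsection*{The metric near a critical point}
Let $p\in\Sigma$. A positive multiple of a suitable $R_s$ with $s>0$ lies on the hypersurface $\{*R^k/k!=f(p)\}$, which is smooth at this point. By Lemma \ref{codim}, the tensors $R$ such that $R^j$ vanishes on some subspace of codimension two form a set of codimension at least $4j+7-2(2j+2)=3$. (For $j=0$ this set is empty.) So there is a nearby tensor $R_p$ on the hypersurface with property (2).

Choose a metric $g^1$ near $p$ with $g^1(p)=g_0(p)$ and curvature $R_p$ at $p$. Pulling it back by a local diffeomorphism tangent to the identity, we may assume $dv_{g^1}=\mu$. Let $\mathcal L$ be the principal part of $DK_{g^1}$ on traceless tensors, frozen at $p$ in an orthonormal frame. Its symbol is surjective. Substitute
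\[
g=g^1\exp\bigl(r^2(\mathcal L^*v)(x/r)\bigr)
\]
into $K_g=f$, where $v\in C^{4,1/2}$ is a function on the unit ball with zero Dirichlet data. At $r=0$ the rescaled equation has the solution $v=0$, and its linearization $\mathcal L\mathcal L^*$ is invertible. For small $r$ the implicit function theorem gives a small solution, which is smooth in the interior by elliptic regularity. So near $p$ we have a metric with $K_g=f$ and curvature close to $R_p$. Patch it to $g_0$ in a small ball and normalize the volume element.

\subsection*{Extension of the formal solution}
Let $\Gamma_i=\{\sigma_1>0,\dots,\sigma_i>0\}$ be the G\aa rding cone, with $\Gamma_0$ the whole space. It is a connected component of $\{\sigma_i>0\}$, and restriction to a hyperplane maps $\Gamma_i$ into $\Gamma_{i-1}$ \cite{CNS}. For a unit covector $\omega$ we have $\sigma_l(B+s\hat\omega)=\sigma_l(B)+s\,\sigma_{l-1}(B|_{\ker\omega})$. Letting $s$ increase from $0$, we get:
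\begin{itemize}
\item[($*$)] if the restriction of $B$ to some hyperplane lies in $\Gamma_{i-1}$, then $\sigma_i(B)>0$ implies $B\in\Gamma_i$, and $\sigma_i(B)\ge0$ implies $B\in\overline\Gamma_i$.
\end{itemize}

Let $\mathcal B$ be the set of $B\in\CC^1(H)$ such that $B|_\Pi\in\Gamma_{k-1}$ and $B|_{\Pi'}\notin\overline\Gamma_{k-1}$ for some hyperplanes $\Pi,\Pi'\subset H$. Applying ($*$) to $\Pi\cap\Pi'\subset\Pi'$ gives $\sigma_{k-1}(B|_{\Pi'})<0$. So $\gamma B$ is hyperbolic for $B\in\mathcal B$.

In a shell around $p$ we deform $R|_H$, through hyperbolic tensors, to a field of this type. First move the curvature tensor to the nearby multiple of $R_s$, and rescale it to $R_s$. Next add $\epsilon(|\xi_+|^2-|\xi_-|^2)g$ to $B$, where $\xi=dt/|dt|$ and $\epsilon$ increases from $0$ to a small value. Adding a small multiple of $g$ to $B$ gives the zero entry of the table the sign of that multiple, since the derivative of this entry is $(j+2)z>0$. So for $\epsilon>0$ the trace \eqref{trace} is negative for all $\xi$, and the trace on $V_-$ is positive. These traces are still independent of $s$, and we decrease $s$ to $0$.

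The resulting form $B|_H$ lies in $\mathcal B$. Indeed, the negative trace provides $\Pi'$. The positive trace provides $\omega\in V_-$ with $\sigma_{k-1}(B|_\Pi)>0$ for $\Pi=H\cap\ker\omega$. The form $B|_{\ker\omega}$ is close to the form with eigenvalues $(\alpha,\alpha,\beta,1,\dots,1,0,\dots,0)$. The latter has $\sigma_{k-1}=\alpha z>0$, and lies in $\Gamma_{k-1}$ by ($*$). Hence $B|_\Pi\in\Gamma_{k-2}$, and so $B|_\Pi\in\Gamma_{k-1}$.

It remains to extend a section of $\mathcal B$ from the shells over the rest of $M$. For $B\in\CC^1(H)$, let $z_-(B)$ and $z_+(B)$ be the minimum and the maximum over hyperplanes $\Pi$ of the continuous function $\sup\{y:(B-y\gamma)|_\Pi\in\Gamma_{k-1}\}$. Then $B-y\gamma\in\mathcal B$ if and only if $z_-<y<z_+$.

If $z_-=z_+=y$, then $\sigma_{k-1}$ vanishes on all restrictions of $B-y\gamma$ to hyperplanes. Summing over the coordinate hyperplanes of an eigenbasis, without and with the eigenvalues as weights, gives $\sigma_{k-1}(B-y\gamma)=\sigma_k(B-y\gamma)=0$. Since the eigenvalues are real, at most $k-2$ of them are nonzero. So $B$ has an eigenvalue of multiplicity at least $k+1$. This is a condition of codimension $k(k+3)/2>n$.

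A generic extension $B$ of our section therefore has $z_-<z_+$ everywhere. Choose a smooth function $y$ between them which vanishes on the shells, and put $Q=\gamma(B-y\gamma)$. \qed

\section{Proof of Lemma \ref{codim}}\label{appB}

For $j=1$ the cone is a point in a space of dimension $20$. Let $j\ge2$. The codimension of a complex cone is at least that of its intersection with a linear subspace, computed in that subspace. We use the subspace of the tensors $\gamma B$, where $\gamma$ is the standard form and $B$ is a complex symmetric matrix.

The equation $(\gamma B)^j=0$ says that the coefficient of $s^j$ vanishes in every minor of order $2j$ of $I+sB$. Multiplying by $\gamma$, we get the same for the minors of order $2j+1$. Equivalently, this coefficient vanishes in
\begin{equation}\label{series}
\det(I+sB)\,\Lambda^2(I+sB)^{-1}\qquad\text{and}\qquad\det(I+sB)\,(I+sB)^{-1}=\sum T_is^i .
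\end{equation}
We have
\[
\tr T_i=(2j+2-i)\sigma_i,\qquad\tr(BT_i)=(i+1)\sigma_{i+1},\qquad T_{i+1}=\sigma_{i+1}I-BT_i ,
\]
where products are now matrix products. So $T_j=0$ gives $\sigma_i=0$ for all $i\ge j$. Thus $\det(I+sB)$ has degree $j-l$ with $1\le l\le j$, and the restriction $B_0$ of $B$ to its generalized kernel has size $r=j+2+l$. Let $n_1\ge n_2\ge\cdots$ be the sizes of its Jordan blocks.

Restrict \eqref{series} to the generalized kernel, and separate the terms by their degree in $B_0$, using the grading given by a Jordan basis. The terms of lowest degree give
\[
B_0^l=0,\qquad\sum_{a=0}^lB_0^av\wedge B_0^{l-a}v'=0\quad\text{for all }v,v' .
\]
Hence $n_1\le l$, and there are at least two blocks. Taking for $v,v'$ generators of the two largest blocks, we get $n_1+n_2\le l+1$. Consequently $n_3\le(l+1)/2$ and $n_3+n_4\le l+1$.

Similar complex symmetric matrices are orthogonally similar. The normal space to the orthogonal orbit of $B_0$ consists of the symmetric matrices commuting with $B_0$, and has dimension $\sum_ii\,n_i$. So the matrices $B$ with the given block sizes for the eigenvalue zero have codimension
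\begin{align*}
\sum_ii\,n_i&=\sum_{i\ge0}(r-n_1-\dots-n_i)\\
&\ge(j+2+l)+(j+2)+(j+1)+\Bigl(j+1-\frac{l+1}2\Bigr)+(j-l)\ \ge\ \frac{9j+11}2 .
\end{align*}
For $j\geq2$ the right-hand side exceeds $4j+6$. \qed

\begin{thebibliography}{99}

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.

\bibitem{CGY} S.-Y. A. Chang, M. Gursky, P. Yang, \emph{An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature}, Ann. of Math. 155 (2002), 709--787.

\bibitem{Chern} S.-S. Chern, \emph{A simple intrinsic proof of the Gauss--Bonnet formula for closed Riemannian manifolds}, Ann. of Math. 45 (1944), 747--752.

\bibitem{CB} Y. Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. 12 (1969), 16--35.

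\bibitem{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{JZ} M. Jovanovic, I. Zelenko, \emph{$h$-principle for corank two distributions of odd rank and maximal first Kronecker index}, arXiv:2609.38214.

\bibitem{Kallen} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978), 29--50.

\bibitem{Kazdan} J. Kazdan, \emph{Prescribing the curvature of a Riemannian manifold}, CBMS Regional Conf. Ser. in Math. 57, Amer. Math. Soc., 1985.

\bibitem{KW1} J. Kazdan, F. Warner, \emph{Curvature functions for compact $2$-manifolds}, Ann. of Math. 99 (1974), 14--47.

\bibitem{KW2} J. Kazdan, F. Warner, \emph{Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures}, Ann. of Math. 101 (1975), 317--331.

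\bibitem{Kulkarni} R. Kulkarni, \emph{On the Bianchi identities}, Math. Ann. 199 (1972), 175--204.

\bibitem{Labbi} M.-L. Labbi, \emph{Variational properties of the Gauss--Bonnet curvatures}, Calc. Var. Partial Differential Equations 32 (2008), 175--189.

\bibitem{Lohkamp} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. 142 (1995), 457--498.

\bibitem{MAdP} J. Mart\'inez-Aguinaga, \'A. del Pino, \emph{Convex integration with avoidance and hyperbolic $(4,6)$ distributions}, arXiv:2112.14632.

\bibitem{MS} S. M\"uller, V. \v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. 1 (1999), 393--422.

\bibitem{Nash} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.

\bibitem{Spring} D. Spring, \emph{Convex integration theory}, Birkh\"auser, 1998.

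\bibitem{Viaclovsky} J. Viaclovsky, \emph{Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. 101 (2000), 283--316.

\bibitem{WW} N. Wallach, F. Warner, \emph{Curvature forms for $2$-manifolds}, Proc. Amer. Math. Soc. 25 (1970), 712--713.

\end{thebibliography}

\end{document}
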